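\documentclass[letterpaper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\w}{\omega}
\newcommand{\dK}{d_{\mathrm{K}}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\sd}{sd}

\newtheorem{theorem}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{definition}[lem]{Definition}
\numberwithin{equation}{section}

\title[Berry--Esseen theorem and its converse]{Berry--Esseen theorem and its converse on hyperbolic spaces and Teichm\"uller spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the speed of convergence in the central limit theorem for the displacement and the translation length of a random walk on a Gromov hyperbolic space, on Teichm\"uller space, or on any geodesic space with contracting isometries. The Berry--Esseen rate $n^{-1/2}$ holds if and only if the walk has finite third moment. For every other walk with finite second moment we find the exact order of the error. Both statements come from a comparison, with error $O(n^{-1/2})$, between the walk and a sum of i.i.d.\ real random variables. This comparison also holds for arbitrary quasimorphisms. When the second moment is infinite, a qualitative comparison identifies all limit laws.

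\medskip
\noindent{\bf MSC classes:} 20F67, 30F60, 60F05, 60G50
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

In this paper $(X,d)$ is a geodesic metric space with a base point $o$, and $G$ is a countable group of isometries of $X$. We fix a probability measure $\mu$ on $G$ that is \emph{non-elementary}: the semigroup generated by its support contains two independent contracting isometries. This covers the non-elementary discrete measures on the isometry group of Teichm\"uller space or of a Gromov hyperbolic space, geodesic or not (see Subsection \ref{sub:contracting}). The random walk is $\w_n=g_1\cdots g_n$, where the $g_i$ are independent with law $\mu$.

We write $|g|=d(o,go)$ for the displacement and $\tau(g)=\lim_k|g^k|/k$ for the translation length. The moments of $\mu$ are those of $|g_1|$, and $\lambda=\lim_n\E|\w_n|/n$ is the escape rate. The measure $\mu$ is \emph{non-arithmetic} if $\tau$ is non-constant on $\supp\mu^{*n}$ for some $n$. All our results treat the two quantities together:
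\[
Y_n\ \text{ denotes either }\ d(o,\w_no)\ \text{ or }\ \tau(\w_n).
\]

Under a finite second moment, the central limit theorem (CLT) for the displacement is due to Benoist and Quint \cite{BQ} on proper hyperbolic spaces and to Horbez \cite{Hor} on Teichm\"uller space. Mathieu and Sisto \cite{MS} showed how to deduce CLTs from deviation inequalities. Choi \cite{Choi} combined their method with Gou\"ezel's pivotal times \cite{Gou}. He proved, on all Gromov hyperbolic spaces and on Teichm\"uller space, that $(Y_n-n\lambda)/\sqrt n$ tends to a Gaussian law of variance $\sigma^2>0$ if $\mu$ is non-arithmetic with finite second moment. He also proved that no centering gives convergence at scale $\sqrt n$ if the second moment is infinite. He later extended these results to spaces with contracting isometries \cite{ChoiI,ChoiII}. These theorems give no rate of convergence.

Rates have been studied mostly for products of random matrices. Le Page \cite{LeP} obtained the rate $n^{-1/2}$ under an exponential moment, and Cuny, Dedecker, Merlev\`ede and Peligrad \cite{CDMP} obtained it under a fourth moment. A third moment suffices in $\mathrm{SL}_2(\mathbb C)$ by Dinh, Kaufmann and Wu \cite{DKW}. Recently Cai, Shao, Xiao and Zhang \cite{CSXZ} proved the rate $n^{1-p/2}$ for the norm under a $p$-th moment, $2<p\le3$, in every dimension. For counting measures on hyperbolic groups, see Cantrell \cite{Can}. The matrix arguments use a cocycle that depends regularly on a point of a contracted boundary. In our setting distances are additive only up to an error, which need not decay with the scale. We are not aware of an earlier Berry--Esseen theorem on general hyperbolic spaces or on Teichm\"uller space, even for finitely supported $\mu$.

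Our main result gives the order of the error throughout the range in which the CLT holds. Let $\Phi$ be the standard normal distribution function and put
\[
\varepsilon_n:=\E\Big[|g_1|^2\min\Big(1,\frac{|g_1|}{\sqrt n}\Big)\Big].
\]

\begin{theorem}[Berry--Esseen theorem and its converse]\label{thm:BE}
Let $\mu$ be non-arithmetic with finite second moment. There are $\sigma,c,C>0$ such that, for all $n\ge1$, the error
\[
\mathcal E_n:=\sup_{x\in\R}\Big|\Prob\Big(\frac{Y_n-n\lambda}{\sigma\sqrt n}\le x\Big)-\Phi(x)\Big|
\]
satisfies
\[
c\,\varepsilon_n-\frac{C}{\sqrt n}\ \le\ \mathcal E_n\ \le\ C\varepsilon_n .
\]
In particular:
\begin{enumerate}
\item if $\mu$ has finite third moment, then $\mathcal E_n=O(n^{-1/2})$;
\item if not, then $\sqrt n\,\mathcal E_n\to\infty$, and $\mathcal E_n\asymp\varepsilon_n$ for large $n$;
\item for $2<p<3$, we have $\mathcal E_n=O(n^{1-p/2})$ if and only if $\Prob(|g_1|>x)=O(x^{-p})$.
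\end{enumerate}
\end{theorem}

The rate in (1) cannot be improved in general. Indeed, if $d$ is integer-valued on the orbit of $o$, then the law of $|\w_n|$ has atoms of mass at least $c/\sqrt n$. For sums of i.i.d.\ real variables, two-sided estimates of this kind are classical and go back to Ibragimov, Osipov, Rozovskii and Hall; see \cite{Hall}. We reduce Theorem \ref{thm:BE} to that case. Let $\dK(Y,Y')=\sup_x|\Prob(Y\le x)-\Prob(Y'\le x)|$.

\begin{theorem}[Comparison with a real random walk]\label{thm:compare}
Let $\mu$ be non-arithmetic with finite second moment. There is a real random variable $\xi$ with mean $\lambda$ and variance $\sigma^2>0$, coupled with $g_1$ so that $\xi-|g_1|$ is bounded, with the following property. The sum $S_n$ of $n$ independent copies of $\xi$ satisfies
\[
\dK(Y_n,S_n)\le \frac{C}{\sqrt n}\qquad(n\ge1).
\]
\end{theorem}

Note that the error here is $n^{-1/2}$ although only a second moment is assumed. The next result treats the remaining measures and contains Choi's converse to the CLT.

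\begin{theorem}[Infinite second moment]\label{thm:heavy}
If $\mu$ has infinite second moment, then there are constants $c_n$ such that
\[
\dK\big(Y_n+c_n,\ |g_1|+\dots+|g_n|\big)\longrightarrow0 .
\]
Hence $(Y_n-b_n)/a_n$ has a non-degenerate limit law for some $a_n>0$ and $b_n\in\R$ if and only if $|g_1|$ lies in the domain of attraction of a stable law. The limit is then of the same type as that law. It is Gaussian exactly when $x\mapsto\E[|g_1|^21_{|g_1|\le x}]$ is slowly varying.
\end{theorem}

For random matrices, convergence to a stable law under the domain of attraction hypothesis is due to P\'eneau \cite{Pen}. The proof of Theorem \ref{thm:heavy} follows his idea that cancellations have much lighter tails than steps.

Bj\"orklund and Hartnick \cite{BH} proved a CLT for arbitrary quasimorphisms. Our method gives the optimal rate there too.

\begin{theorem}[Quasimorphisms]\label{thm:qm}
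Let $G$ be any countable group, $\mu$ any probability measure on $G$, and $f:G\to\R$ a quasimorphism with $\E f(g_1)^2<\infty$. Suppose that the homogenization of $f$ is non-constant on $\supp\mu^{*n}$ for some $n$. Then Theorem \ref{thm:compare} holds with $f(\w_n)$, $f(g_1)$ and $\lim_n\E f(\w_n)/n$ in place of $Y_n$, $|g_1|$ and $\lambda$. In particular, the CLT for $f(\w_n)$ holds with rate $n^{-1/2}$ if $\E|f(g_1)|^3<\infty$.
\end{theorem}

We now describe the difficulty. As in \cite{MS}, we halve the time interval repeatedly and record the defect of additivity at each cut. If the defects are only known to be bounded, each of the $\log n$ scales may contribute a term of order $n$ to the third moment, and a logarithm is lost. Orthogonality shows that the contributions of the scales to a defect are square-summable. We need them to be summable, and this does not follow from moment bounds on a single defect.

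The key point, Proposition \ref{prop:sum}, is that summability is forced because the defect is controlled at \emph{all} cut points simultaneously. We maximize the defect over a Cantor set of cut points. This maximum is bounded above, while the fluctuations at each scale push it upwards. The argument is a variant of the one of Dekking and Host \cite{DH} for branching random walks.

Section \ref{sec:prelim} collects the results that we quote. In Section \ref{sec:align} we obtain the geometric estimates. They are close to those of \cite{Gou,Choi,ChoiI}, but we also need a bound on the defect that depends almost locally on the steps. We derive all of them from a counting argument, in the spirit of entropy compression \cite{MT}, which replaces the pivotal time construction. Section \ref{sec:sum} proves summability, and Section \ref{sec:limit} proves the four theorems.

\section{Preliminaries}\label{sec:prelim}

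The letters $c,C$ denote positive constants that depend only on $X$, $o$ and $\mu$ and may change from line to line. We write $\|\cdot\|_p$ for the $L^p$ norm, $\sd$ for the standard deviation and $\wedge$ for the minimum.

\subsection{Contracting isometries and Schottky sets}\label{sub:contracting}

Let $\pi_A$ be the closest point projection to $A\subseteq X$. The set $A$ is \emph{contracting} if $\pi_A(x)$ is never empty and $\diam(\pi_A(x)\cup\pi_A(y))$ is uniformly bounded over all $x,y$ with $d(x,y)\le d(x,A)$. An isometry $g$ is \emph{contracting} if $n\mapsto g^no$ is a quasigeodesic with contracting image. Two such isometries $g,g'$ are \emph{independent} if $(m,n)\mapsto d(g^mo,g'^no)$ is proper.

Examples are loxodromic isometries of geodesic hyperbolic spaces and pseudo-Anosov mapping classes acting on Teichm\"uller space \cite{Min}. In both cases, elements with disjoint fixed point sets on the boundary are independent. A non-geodesic hyperbolic space embeds isometrically and equivariantly in its injective hull, which is geodesic and hyperbolic \cite{Lang}. This embedding changes neither $|g|$ nor $\tau(g)$.

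A pair of paths $(\gamma,\gamma')$ is \emph{$D$-aligned} if
\[
\diam(\{y\}\cup\pi_\gamma(\gamma'))<D\quad\text{and}\quad\diam(\{x'\}\cup\pi_{\gamma'}(\gamma))<D,
\]
where $y$ is the terminal point of $\gamma$ and $x'$ is the initial point of $\gamma'$. Points count as constant paths. A sequence of paths is $D$-aligned if each adjacent pair is. For $s=(s_1,\dots,s_N)\in G^N$, put $\Pi(s)=s_1\cdots s_N$ and $\gamma(s)=(o,s_1o,s_1s_2o,\dots,\Pi(s)o)$.

The following is our only geometric input. It combines Lemma 3.7 and Propositions 3.11 and 3.18 of \cite{ChoiI}, in the form recalled in \cite[Section 2]{ChoiII}.

\begin{prop}\label{prop:Schottky}
There are $N\ge1$, a set $\mathcal S\subseteq(\supp\mu)^N$ with $128$ elements, and constants $D_0>K_0>0$ and $E_0>0$ with the following properties. Call the $G$-translates of the paths $\gamma(s)$, $s\in\mathcal S$, \emph{axes}.
\begin{enumerate}
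\item For each $x\in X$, all but at most one $s\in\mathcal S$ make both $(x,\gamma(s))$ and $(\gamma(s),\Pi(s)x)$ $K_0$-aligned.
\item Let $\gamma,\gamma'$ be axes with terminal points $y,y'$. If $(y,\gamma')$ and $(\gamma,y')$ are $K_0$-aligned, then $(\gamma,\gamma')$ is $D_0$-aligned.
\item Let $\gamma_1,\dots,\gamma_k$ be axes such that $(x,\gamma_1,\dots,\gamma_k,y)$ is $D_0$-aligned. Then a geodesic $[x,y]$ contains subsegments $\eta_1,\dots,\eta_k$, in this order, such that the initial and terminal points of $\eta_i$ are within $E_0$ of those of $\gamma_i$.
\end{enumerate}
\end{prop}

From now on, \emph{aligned} means $D_0$-aligned.

\subsection{Random walks}

We index the steps by $\Z$ and put $\w_n=(g_{n+1}\cdots g_0)^{-1}$ for $n<0$. For integers $a\le b$ let
\[
g_{a,b}=g_{a+1}\cdots g_b,\qquad U_{a,b}=\sum_{a<i\le b}|g_i|,\qquad \F_{a,b}=\sigma(g_i:a<i\le b).
\]
The \emph{defect} of $u,w\in G$ is $\beta(u,w)=|u|+|w|-|uw|$. It is twice the Gromov product $(u^{-1}o,wo)_o$, so
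\begin{equation}\label{eq:beta}
0\le\beta(u,w)\le2\,d(o,[u^{-1}o,wo]).
\end{equation}

Write $\mu^N=\alpha\,\mathrm{Unif}(\mathcal S)+(1-\alpha)\nu$ with $0<\alpha<1$, and cut $\Z$ into \emph{blocks} $(lN,(l+1)N]$. After enlarging the probability space, we may assume the following. Each block is marked with probability $\alpha$, and its steps have law $\mathrm{Unif}(\mathcal S)$ or $\nu$ according to whether it is marked. Distinct blocks, with their marks, are independent. A marked block is called a \emph{slot}, and its axis is $(\w_{lN}o,\dots,\w_{(l+1)N}o)$.

\subsection{Concentration functions}

For a real random variable $Y$ with characteristic function $\varphi_Y$, let $Q(Y,L)=\sup_x\Prob(x\le Y\le x+L)$. Clearly $Q(Y,sL)\le(s+1)Q(Y,L)$, and
\begin{equation}\label{eq:trivial}
\dK(Y,Y')\le\sup_x\Prob\big(|Y'-x|\le|Y-Y'|\big).
\end{equation}
We use the following classical inequalities, in which the constants are absolute \cite[Chapters III and V]{Pet}. For $L>0$,
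\begin{gather}
cL\int_{-1/L}^{1/L}|\varphi_Y|^2\,dt\ \le\ Q(Y,L)\ \le\ CL\int_{-1/L}^{1/L}|\varphi_Y|\,dt,\label{eq:Q}\\
\dK(Y,Y')\le C\int_{-1/L}^{1/L}\frac{|\varphi_Y-\varphi_{Y'}|}{|t|}\,dt+CQ(Y',L).\label{eq:smooth}
\end{gather}
If $\eta_i$ are i.i.d., then
\begin{equation}\label{eq:Esseen}
Q(\eta_1+\dots+\eta_n,L)\le CL\big(n\,\E(|\eta_1-\eta_2|\wedge L)^2\big)^{-1/2}.
\end{equation}
If moreover they have mean $0$ and variance $1$, then
\begin{equation}\label{eq:Osipov}
\sup_x\big|\Prob(\eta_1+\dots+\eta_n\le x\sqrt n)-\Phi(x)\big|\le C\,\E\big[\eta_1^2\,(1\wedge|\eta_1|/\sqrt n)\big].
\end{equation}

\section{Alignment in random walks}\label{sec:align}

No moment condition is assumed in this section unless it is stated.

\subsection{Collapsible intervals}

\begin{definition}
Let $a\le b$ and $x,y\in X$. Form the list $(\w_ax,\gamma_1,\dots,\gamma_k,\w_by)$, where the $\gamma_i$ are the axes of the slots contained in $(a,b]$, in chronological order. A \emph{move} picks two adjacent entries that are not aligned, at least one of them an axis, and erases the axes among these two. The endpoints are never erased. The interval $(a,b]$ is \emph{$(x,y)$-collapsible} if some sequence of moves erases all the axes.
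\end{definition}

If we make moves until none is possible and some axis survives, then the remaining list is aligned.

\begin{lem}\label{lem:collapse}
There is $K\ge1$ such that for all $a\le b$, all $x,y\in X$ and all $i,j\in\Z$,
\[
\Prob\big((a,b]\text{ is $(x,y)$-collapsible}\ \big|\ g_i,g_j\big)\le Ke^{-(b-a)/K}.
\]
\end{lem}

\begin{proof}
Condition on the marks, on the steps outside the slots, and on the blocks containing $i$ or $j$. The other slots, which we call free, carry independent uniform elements of $\mathcal S$.

Up to translation, the axes of two free slots form a pair $(\gamma(s),\Pi(s)w\gamma(s'))$, where $w$ is the product of the steps between them. Fix $w$. By Proposition \ref{prop:Schottky}(1), the pair $(w^{-1}o,\gamma(s'))$ fails to be $K_0$-aligned for at most one $s'$. For each $s'$, the pair $(\gamma(s),\Pi(s)w\Pi(s')o)$ fails to be $K_0$-aligned for at most one $s$. By Proposition \ref{prop:Schottky}(2), the two axes are therefore non-aligned with probability at most $1/64$. The same bound holds for a free axis and an endpoint, given the steps between them.

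Suppose that a sequence of moves erases all $k$ axes. Label each axis as the first of an erased pair, the second of an erased pair, erased against the left endpoint, or erased against the right endpoint. Everything between the two entries of a move was erased earlier. Hence the pairs nest like brackets, and the labels determine the set of moves. So there are at most $4^k$ candidate sets.

For each candidate, fix an order in which the entries of each move are adjacent when it is made. Whether the entries of the $q$-th move are aligned depends only on the contents of the slots erased by the first $q$ moves. Reveal the slots in this order. Each move that erases only free slots is permitted with conditional probability at most $1/64$, and there are at least $k/2-2$ such moves. The interval is thus collapsible with conditional probability at most $4^k64^{2-k/2}=2^{12-k}$. Finally,
\[
\E[2^{-k}\mid g_i,g_j]\le(1-\alpha/2)^{(b-a)/N-4}.\qedhere
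\]
\end{proof}

\subsection{Consequences for defects}

\begin{lem}\label{lem:dev}
After enlarging $K$, for all $u,w\in G$ and $r\ge0$, each of the following events has probability at most $Ke^{-r/K}$:
\begin{gather*}
\beta(u,\w_rw)>2U_{0,r}+K,\qquad \beta(ug_{-r,0},w)>2U_{-r,0}+K,\\
|\w_rw|-\tau(\w_rw)>2U_{0,r}+K .
\end{gather*}
\end{lem}

\begin{proof}
Suppose that $(0,r]$ is not $(u^{-1}o,wo)$-collapsible. By Proposition \ref{prop:Schottky}(3), the geodesic $[u^{-1}o,\w_rwo]$ passes within $E_0$ of some $\w_lo$ with $0\le l\le r$. The first claim follows from \eqref{eq:beta} and Lemma \ref{lem:collapse}. For the second, use the interval $(-r,0]$.

For the third, let $W=\w_rw$ and let $\gamma_1,\dots,\gamma_k$ be the axes of the slots in $(0,r]$. Extend this list periodically by $\gamma_{i+k}=W\gamma_i$. As long as at least two classes of indices modulo $k$ remain, erase an adjacent non-aligned pair together with its periodic copies, if there is such a pair.

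If at most one class survives, then at least $(k-1)/2$ pairs were erased. They nest like brackets on a cycle, so they are determined by three labels: first, second and surviving. The proof of Lemma \ref{lem:collapse} bounds the conditional probability of this case by $3^k64^{-(k-1)/2}\le2^{3-k}$, and its expectation decays exponentially in $r$.

Otherwise the surviving periodic list is aligned. Let $p$ and $p'$ be the initial and terminal points of a surviving $\gamma_i$ with $1\le i\le k$. By Proposition \ref{prop:Schottky}(3), the geodesic $[p,W^mp']$ passes within $E_0$ of $p,Wp,\dots,W^mp$ in this order. Hence $d(p,W^mp')\ge m(d(p,Wp)-2E_0)$ for all $m$, and
\[
\tau(W)\ge d(p,Wp)-2E_0\ge|W|-2U_{0,r}-2E_0.\qedhere
\]
\end{proof}

\begin{lem}\label{lem:Gamma}
\begin{enumerate}
\item For all $a\le0\le b$ and $R>0$,
\[
\|\beta(g_{a,0},g_{0,b})\wedge R\|_2\le C\big(1+\big\||g_1|\wedge|g_2|\wedge R\big\|_2\big).
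\]
\item Suppose that $\mu$ has finite second moment. Then there is a function $\Gamma\in L^4$ of the steps such that $\beta(g_{a,0},g_{0,b})\le\Gamma$ for all $a\le0\le b$, and
\begin{equation}\label{eq:local}
\big\|\Gamma-\E[\Gamma\mid\F_{-r,r}]\big\|_2\le Ce^{-cr}\qquad(r\ge0).
\end{equation}
\end{enumerate}
\end{lem}

\begin{proof}
Let $A_{a,b}$ be the event that $(a,b]$ is $(o,o)$-collapsible, and put
\[
\Gamma_{a,b}=(U_{a,0}\wedge U_{0,b})1_{A_{a,b}},\qquad\tilde\Gamma=2E_0+2\sum_{a<0<b}\Gamma_{a,b}.
\]
Given $a\le0\le b$, make moves on the list for $(a,b]$, with $x=y=o$, until none is possible. No slot straddles $0$. Let $a'$ be the terminal time of the last surviving slot in $(a,0]$, or $a'=a$ if there is none. Let $b'$ be the initial time of the first surviving slot in $(0,b]$, or $b'=b$ if there is none.

All slots in $(a',b']$ have been erased, and no move jumps over a survivor. So the moves that erased them are also permitted for the interval $(a',b']$, and $A_{a',b'}$ holds. Moreover, $[\w_ao,\w_bo]$ passes within $E_0$ of both $\w_{a'}o$ and $\w_{b'}o$. By \eqref{eq:beta}, we get $\beta(g_{a,0},g_{0,b})\le2E_0+2\Gamma_{a',b'}\le\tilde\Gamma$.

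With $\ell=b-a$ we have $U_{a,0}\wedge U_{0,b}\le\ell\sum_{a<i\le0<j\le b}|g_i|\wedge|g_j|$. Lemma \ref{lem:collapse} then gives, for $p\in\{2,4\}$ and $0<R\le\infty$,
\[
\|\Gamma_{a,b}\wedge R\|_p\le\ell^3\big(Ke^{-\ell/K}\big)^{1/p}\,\big\||g_1|\wedge|g_2|\wedge R\big\|_p .
\]
Summing over $a$ and $b$ proves (1).

Under a second moment, $\E(|g_1|\wedge|g_2|)^4\le(\E|g_1|^2)^2<\infty$, so $\|\Gamma_{a,b}\|_4\le Ce^{-c\ell}$. Let $\Gamma$ be the conditional expectation of $\tilde\Gamma$ given all the steps. The variable $\Gamma_{a,b}$ depends only on the steps in $(a,b]$ and on the marks of the blocks contained in $(a,b]$. Its conditional expectation given the steps is therefore $\F_{a,b}$-measurable. This proves (2).
\end{proof}

\section{Summability of defects}\label{sec:sum}

In this section $\mu$ has finite second moment.

\subsection{A biharmonic length}

We first make a bounded correction to $|\cdot|$. For quasimorphisms, this idea is due to Bj\"orklund and Hartnick \cite{BH}.

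\begin{lem}\label{lem:h}
There is $h:G\to\R$ such that $h(\mathrm{id})=0$, the difference $h-|\cdot|$ is bounded, and $\E h(wg_1)=\E h(g_1w)=h(w)+\lambda$ for all $w\in G$.
\end{lem}

\begin{proof}
Since $\beta(u,\w_n)\le2U_{0,n}$, we have
\[
\beta(u,\w_n)\le K+2\sum_{r=1}^n|g_r|\,1\{\beta(u,\w_n)>2U_{0,r-1}+K\}.
\]
Given $g_r,\dots,g_n$, the $r$-th event has probability at most $Ke^{-(r-1)/K}$ by Lemma \ref{lem:dev}. So $\E\beta(u,\w_n)\le C$ for all $u$ and $n$. Likewise $\E\beta(g_{-m,0},w)\le C$ for all $w$ and $m$.

Put $\ell_n=\E|\w_n|$ and $h_{m,n}(w)=\E|g_{-m,0}\,w\,\w_n|-\ell_{m+n}$. The bounds just proved give $|\ell_{m+n}-\ell_m-\ell_n|\le C$ and $|h_{m,n}(w)-|w||\le C$. Also,
\begin{align*}
\E h_{m,n}(wg_1)&=h_{m,n+1}(w)+\ell_{m+n+1}-\ell_{m+n},\\
\E h_{m,n}(g_1w)&=h_{m+1,n}(w)+\ell_{m+n+1}-\ell_{m+n}.
\end{align*}
Let $h_L$ be the average of $h_{m,n}$ over $0\le m,n<L$. By telescoping, both $\E h_L(wg_1)$ and $\E h_L(g_1w)$ equal $h_L(w)+\ell_L/L+O(1/L)$. Take a pointwise subsequential limit and use dominated convergence.
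\end{proof}

For $a\le j\le b$, define
\[
H_{a,b}=h(g_{a,b})-\lambda(b-a),\qquad\Delta_j^{a,b}=H_{a,b}-H_{a,j}-H_{j,b}.
\]
By Lemma \ref{lem:h}, whenever $a'\le a\le j\le b\le b'$,
\begin{equation}\label{eq:mart}
\E[H_{a',b'}\mid\F_{a,b}]=H_{a,b},\qquad\E[\Delta_j^{a',b'}\mid\F_{a,b}]=\Delta_j^{a,b}.
\end{equation}
In particular, $\Delta_j^{a,b}$ is orthogonal to all functions of $(g_i)_{i\le j}$ and to all functions of $(g_i)_{i>j}$. Let $\Gamma_j$ be the function $\Gamma$ evaluated on the shifted steps $(g_{i+j})_i$. After adding a constant to $\Gamma$, we have
\begin{equation}\label{eq:dom}
|\Delta_j^{a,b}|\le\Gamma_j .
\end{equation}

Let $v(n)=\E H_{0,n}^2$. The variables $D_s=H_{-s,1}-H_{-s,0}=H_{0,1}+\Delta_0^{-s,1}$, $s\ge0$, form a martingale in $s$ that is bounded in $L^2$. Hence $\E D_s^2=v(s+1)-v(s)$ increases to a finite limit $\sigma^2$. Put $\theta(s)=\sigma^2-v(s+1)+v(s)\ge0$. Then
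\begin{equation}\label{eq:D}
\|D_{s'}-D_s\|_2^2\le\theta(s)\qquad(s'\ge s),
\end{equation}
and the same holds for the mirror images $H_{-1,s}-H_{0,s}$. By orthogonality,
\[
\|\Delta_0^{-m,n}\|_2^2=v(m+n)-v(m)-v(n)=\sum_{0\le s<n}\big(\theta(s)-\theta(s+m)\big).
\]
Letting $m\to\infty$ and then $n\to\infty$ shows that $\sum_s\theta(s)\le\|\Gamma\|_2^2$. With $T(n)=\sum_{s\ge n}\theta(s)$ we obtain
\begin{equation}\label{eq:T}
\begin{aligned}
\kappa_n:=n\sigma^2-v(n)&=T(0)-T(n),\\
\|\Delta_0^{-m,n}\|_2^2&=T(0)-T(m)-T(n)+T(m+n).
\end{aligned}
\end{equation}

If $\sigma=0$, then $v\equiv0$, so $h=\lambda n$ on $\supp\mu^{*n}$ for every $n$. This gives $\tau(g)=\lim_kh(g^k)/k=\lambda n$ on $\supp\mu^{*n}$. Thus \emph{$\sigma>0$ when $\mu$ is non-arithmetic}.

\subsection{Maximal defects}

The size of the defect at scale $4^k$ is measured by
\[
e_k:=\big(T(4^k)-T(4^{k+1})\big)^{1/2}\qquad(k\ge0).
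\]
It is clear that $\sum e_k^2<\infty$. The following stronger statement is the core of the paper.

\begin{prop}\label{prop:sum}
We have $\sum_ke_k<\infty$.
\end{prop}

\begin{proof}
A \emph{$k$-interval} is an integer interval $J=(a,b]$ with $b-a=4^k$. For $k\ge1$, its \emph{children} are its second and third quarters. Let $\mathcal C(J)=\{a\}$ if $k=0$. For $k\ge1$, let $\mathcal C(J)$ be the union of the sets $\mathcal C$ of the two children. Then $\mathcal C(J)$ has $2^k$ points, and for $k\ge1$ they lie in $[a+4^{k-1},b-4^{k-1}]$.

Write $\F_J=\F_{a,b}$, $\Delta_j^J=\Delta_j^{a,b}$ and $\Gamma_j^J=\E[\Gamma_j\mid\F_J]$, and define
\[
M^\pm(J)=\max_{j\in\mathcal C(J)}\big(\pm\Delta_j^J-\Gamma_j^J\big).
\]
These variables lie in $L^2$, and their laws depend only on $k$. By \eqref{eq:dom} and \eqref{eq:mart},
\begin{equation}\label{eq:M}
\begin{gathered}
M^\pm(J)\le0,\qquad\E M^\pm(J)\ge-\E\Gamma,\\
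\E[M^\pm(J')\mid\F_J]\ge M^\pm(J)\quad\text{if $J$ is a child of $J'$}.
\end{gathered}
\end{equation}
In this proof, constants written $C$ do not depend on the parameter $r$ introduced below.

\medskip
\noindent\emph{Step 1: enlarging the interval.}
Let $k,r\ge1$, and let the $k$-interval $J=(a,b]$ be a descendant of the $(k+r)$-interval $J'=(a',b']$. Put $I_j=\Delta_j^{J'}-\Delta_j^J$. Fix $j_0\in\mathcal C(J)$, and let
\[
I=I_{j_0},\qquad\mathcal R=\max_{j\in\mathcal C(J)}|I_j-I|+\max_{j\in\mathcal C(J)}|\Gamma_j^{J'}-\Gamma_j^J| .
\]
Evaluating at a maximizer for $M^\pm(J)$ gives
\begin{equation}\label{eq:point}
M^\pm(J')\ge M^\pm(J)\pm I-\mathcal R .
\end{equation}
We claim that
\begin{gather}
\|\mathcal R\|_2\le8e_{k-1}+C2^{-k},\label{eq:R}\\
-2e_{k+r-1}^2\ \le\ \|I\|_2^2-(e_k^2+\dots+e_{k+r-1}^2)\ \le\ 2e_{k-1}^2.\label{eq:I}
\end{gather}

To see \eqref{eq:R}, write
\[
I_j=(H_{a',b'}-H_{a,b})-(H_{a',j}-H_{a,j})-(H_{j,b'}-H_{j,b}).
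\]
The second bracket is a martingale in $j$. By \eqref{eq:D}, its increment from $j$ to $j+1$ has variance at most $\theta(j-a)$. Over $a+4^{k-1}\le j<b$ these variances sum to at most $e_{k-1}^2$. By Doob's inequality, the oscillation of this bracket on $\mathcal C(J)$ has $L^2$ norm at most $4e_{k-1}$. The third bracket is treated in the same way, with time reversed. Next, $(j-4^{k-1},j+4^{k-1}]\subseteq J$ for each of the $2^k$ points $j\in\mathcal C(J)$. So \eqref{eq:local} gives $\|\Gamma_j^{J'}-\Gamma_j^J\|_2\le C\exp(-c4^k)$, and \eqref{eq:R} follows.

For \eqref{eq:I}, use \eqref{eq:mart} and \eqref{eq:T} to get
\begin{align*}
\|I\|_2^2={}&[T(j_0-a)-T(j_0-a')]+[T(b-j_0)-T(b'-j_0)]\\
&-[T(4^k)-T(4^{k+r})].
\end{align*}
The last bracket equals $e_k^2+\dots+e_{k+r-1}^2$. The numbers $j_0-a$ and $b-j_0$ lie in $[4^{k-1},4^k]$, while $j_0-a'$ and $b'-j_0$ lie in $[4^{k+r-1},4^{k+r}]$. Hence each of the first two brackets, minus the last one, lies in $[-e_{k+r-1}^2,e_{k-1}^2]$. This proves \eqref{eq:I}.

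\medskip
\noindent\emph{Step 2: almost constant majorants.}
Fix a sign and drop it from the notation. Let $M_k=M((0,4^k])$ and
\[
\psi_k=\inf\big\{\E Z+\tfrac12\sd(Z)\ :\ Z\in L^2(\F_{0,4^k}),\ Z\ge M_k\big\}.
\]
By \eqref{eq:M}, $-\E\Gamma\le\psi_k\le0$. Choose $Z_k$ that attains this infimum within $2^{-k}$, and put $c_k=\E Z_k$ and $s_k=\sd(Z_k)$.

Let $J_1,J_2$ be the children of $(0,4^{k+1}]$. By \eqref{eq:M}, the variable $\E[Z_{k+1}\mid\F_{J_i}]$ is a majorant of $M(J_i)$, and it has mean $c_{k+1}$. Since $\F_{J_1}$ and $\F_{J_2}$ are independent, the variances of these two majorants add up to at most $s_{k+1}^2$. One of them therefore has standard deviation at most $s_{k+1}/\sqrt2$. By shift invariance,
\[
\psi_k\le c_{k+1}+\frac{s_{k+1}}{2\sqrt2}\le\psi_{k+1}+2^{-k}-\frac{s_{k+1}}7 .
\]
As $(\psi_k)$ is bounded, it follows that $\sum s_k<\infty$ and $\sum|\psi_{k+1}-\psi_k|<\infty$. Since $|c_k-\psi_k|\le s_k+2^{-k}$, we conclude that
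\begin{equation}\label{eq:cs}
\sum_k\big(s_k+|c_{k+1}-c_k|\big)<\infty .
\end{equation}

\medskip
\noindent\emph{Step 3: concentration of the maximum.}
Let $d_k=\|M_k-c_k\|_2$. From $M_k\le Z_k$ we get $\|(M_k-c_k)_+\|_2\le s_k$. Taking $Z=M_k$ in the definition of $\psi_k$ gives $c_k\le\E M_k+\frac12d_k+2^{-k}$. Therefore
\[
\E(c_k-M_k)_+\le\tfrac12d_k+s_k+2^{-k}.
\]
The variables $P_i=(c_k-M(J_i))_+$, $i=1,2$, are independent, so
\[
\|P_1\wedge P_2\|_2\le(\E P_1P_2)^{1/2}=\E(c_k-M_k)_+ .
\]
For $k\ge1$, apply Step 1 with $r=1$ to both children. It gives $M_{k+1}\ge\max_iM(J_i)-\mathcal R'$, where $\mathcal R'\ge0$ and $\|\mathcal R'\|_2\le C(e_k+e_{k-1}+2^{-k})$. Thus
\[
(c_{k+1}-M_{k+1})_+\le|c_{k+1}-c_k|+P_1\wedge P_2+\mathcal R' .
\]
Combining these bounds, we find
\[
d_{k+1}\le\tfrac12d_k+s_k+s_{k+1}+|c_{k+1}-c_k|+C(e_k+e_{k-1}+2^{-k}).
\]
Put $\Sigma_n=e_0+\dots+e_n$. Summing over $k$ and using \eqref{eq:cs} gives
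\begin{equation}\label{eq:d}
\sum_{k\le n}d_k\le C+C\Sigma_n .
\end{equation}

\medskip
\noindent\emph{Step 4: conclusion.}
Restore the signs and let $r$ be arbitrary. The two inequalities \eqref{eq:point} give $|I|\le\mathcal R+\sum_\pm|M^\pm(J')-M^\pm(J)|$. By Cauchy--Schwarz, \eqref{eq:I} and \eqref{eq:R},
\begin{align*}
\frac{e_k+\dots+e_{k+r-1}}{\sqrt r}&\le\|I\|_2+2e_{k+r-1}\\
&\le\sum_\pm\big(d_k^\pm+d_{k+r}^\pm+|c_{k+r}^\pm-c_k^\pm|\big)+8e_{k-1}+2e_{k+r-1}+C2^{-k}.
\end{align*}
Sum over $1\le k\le n$, using \eqref{eq:cs}, \eqref{eq:d} and $e_k\le\sqrt{T(0)}$. We obtain
\[
\sqrt r\,\Sigma_n\le C_r+C\Sigma_n ,
\]
where $C_r$ depends on $r$ but not on $n$, and $C$ depends on neither. Choosing $r$ with $\sqrt r\ge C+1$ shows that $(\Sigma_n)$ is bounded.
\end{proof}

\section{Limit theorems}\label{sec:limit}

The \emph{halving tree} of $(0,n]$ is obtained by repeatedly splitting each interval of length $m\ge2$ into intervals of lengths $\lfloor m/2\rfloor$ and $\lceil m/2\rceil$. It has $n-1$ splittings. At depth $i$ it has at most $2^i$ intervals, which are disjoint and have length at most $\lceil n/2^i\rceil$.

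\subsection{Infinite second moment}

\begin{proof}[Proof of Theorem \ref{thm:heavy}]
Let $V(R)=\E(|g_1|\wedge R)^2=\int_0^R2x\,\Prob(|g_1|>x)\,dx$, which tends to infinity with $R$. Then
\[
\E(|g_1|\wedge|g_2|\wedge R)^2=\int_0^R2x\,\Prob(|g_1|>x)^2\,dx=o(V(R)).
\]
By Lemma \ref{lem:Gamma}(1), there is a function $\eta(R)\to0$ such that every defect $\beta=\beta(g_{a,j},g_{j,b})$ satisfies $\E(\beta\wedge R)^2\le\eta(R)V(R)$.

The function $V(R)/R^2$ is continuous and positive, and it decreases to $0$. So for each fixed $\Lambda>0$, the equation $nV(R)/R^2=\Lambda$ has a solution for large $n$, and this solution tends to infinity with $n$. Letting $\Lambda$ grow slowly, we find $R_n\to\infty$ such that
\[
\Lambda_n:=nV(R_n)/R_n^2\to\infty\quad\text{and}\quad\Lambda_n\eta(R_n)\to0 .
\]

The difference $U_{0,n}-|\w_n|$ is the sum of the $n-1$ defects $\beta$ at the splittings of the halving tree. The probability that one of them exceeds $R_n$ is at most $\Lambda_n\eta(R_n)$. Let $c_n$ be the expectation of $\sum(\beta\wedge R_n)$. Defects at the same depth are independent, so this sum has standard deviation at most
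\[
\sum_{2^i<n}\big(2^i\eta(R_n)V(R_n)\big)^{1/2}\le CR_n\sqrt{\Lambda_n\eta(R_n)}=o(R_n).
\]
Moreover, the variables $|\w_n|-\tau(\w_n)$ are tight by Lemma \ref{lem:dev}. Hence $\Prob(|Y_n+c_n-U_{0,n}|>R_n)\to0$.

Let $m$ be a median of $|g_2|$. For large $R$,
\[
\E\big(\big||g_1|-|g_2|\big|\wedge R\big)^2\ge\tfrac12\E\big((|g_1|-m)_+\wedge R\big)^2\ge\tfrac14V(R).
\]
So \eqref{eq:Esseen} gives $Q(U_{0,n},R_n)\le C\Lambda_n^{-1/2}\to0$, and the first assertion follows from \eqref{eq:trivial}. The distance $\dK$ is invariant under increasing affine maps. The remaining assertions therefore follow from the classical theory of i.i.d.\ sums \cite[Section XVII.5]{Fel}.
\end{proof}

\subsection{Characteristic functions}

From now on $\mu$ is non-arithmetic with finite second moment. Let $\epsilon$ be a uniform sign that is independent of the steps, and define
\[
\xi=h(g_1)+\sqrt{\kappa_1}\,\epsilon,\qquad\zeta(t)=\E e^{it(\xi-\lambda)},\qquad\varphi_n(t)=\E e^{itH_{0,n}}.
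\]
Then $\xi-|g_1|$ is bounded, $\E\xi=\lambda$ and $\Var\xi=v(1)+\kappa_1=\sigma^2>0$. Fix $t_0\in(0,1]$ such that $|\zeta(t)|\le e^{-\sigma^2t^2/4}$ for $|t|\le t_0$.

\begin{prop}\label{prop:char}
We have $|\varphi_n(t)-\zeta(t)^n|\le C|t|$ for all $n\ge1$ and $t\in\R$.
\end{prop}

\begin{proof}
We may assume $|t|\le1$. For $n\ge2$, let $m=\lfloor n/2\rfloor$ and $m'=\lceil n/2\rceil$. Put $A=H_{-m,0}$, $A'=H_{0,m'}$ and $\Delta=\Delta_0^{-m,m'}$. Then $\varphi_n=\E[e^{it(A+A')}e^{it\Delta}]$, and we expand the factor $e^{it\Delta}$.

Let $\mathcal G_k=\F_{-4^k,4^k}$. Put $\delta_0=\E[\Delta\mid\mathcal G_0]$ and $\delta_k=\E[\Delta\mid\mathcal G_k]-\E[\Delta\mid\mathcal G_{k-1}]$ for $k\ge1$. Then $\Delta$ is the sum of the $\delta_k$ with $4^{k-1}<n$. For $k\ge1$, the variable $\delta_k$ is the conditional expectation of $\Delta_0^{-4^k,4^k}-\Delta_0^{-4^{k-1},4^{k-1}}$ given $\F_{-m,m'}$. So \eqref{eq:T} gives $\|\delta_k\|_2^2\le2e_{k-1}^2$. With the convention $e_{-1}=1$, we have $\|\delta_k\|_2\le Ce_{k-1}$ for all $k\ge0$.

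Put
\[
\chi_k=\E[e^{itA}\mid\mathcal G_k]-\varphi_m,\qquad\chi_k'=\E[e^{itA'}\mid\mathcal G_k]-\varphi_{m'} .
\]
The first is a function of $(g_i)_{i\le0}$ and the second of $(g_i)_{i>0}$. Since $\delta_k$ is orthogonal to functions of either kind,
\[
\E[\delta_ke^{it(A+A')}]=\E[\delta_k\chi_k\chi_k'].
\]
With $l=4^k\wedge m'$, the variable $H_{l,m'}$ is independent of $\mathcal G_k$, and $\|A'-H_{l,m'}\|_2^2=v(m')-v(m'-l)\le\sigma^24^k$. Hence $\|\chi_k'\|_2\le\sigma2^k|t|$, and likewise for $\chi_k$. As $\chi_k$ and $\chi_k'$ are independent, we get
\[
\big|\E[\Delta e^{it(A+A')}]\big|\le Ct^2\sum_{4^{k-1}<n}4^ke_{k-1}.
\]
For the second order term we have
\[
\big|\E[\Delta^2e^{it(A+A')}]-\varphi_m\varphi_{m'}\E\Delta^2\big|\le2|t|\,\|\Gamma\|_4^2\,\|A+A'\|_2\le C|t|\sqrt n .
\]
The Taylor remainder is at most $|t|^3\E\Gamma^3$. Altogether,
\[
\big|\varphi_n-\varphi_m\varphi_{m'}e^{-t^2\E\Delta^2/2}\big|\le C\rho_n|t|^3,\qquad\rho_n:=\sqrt n+\sum_{4^{k-1}<n}4^ke_{k-1}.
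\]
The sequence $(\rho_n)$ is increasing, and Proposition \ref{prop:sum} gives $\sum_l2^{-l}\rho_{2^l}<\infty$.

Let $\tilde\varphi_n=\varphi_ne^{-\kappa_nt^2/2}$, so that $|\tilde\varphi_n|\le1$. Since $\E\Delta^2=\kappa_m+\kappa_{m'}-\kappa_n$, we obtain $|\tilde\varphi_n-\tilde\varphi_m\tilde\varphi_{m'}|\le C\rho_n|t|^3$. Add these errors over the halving tree. If $2^{L-1}<n\le2^L$, this gives
\[
|\tilde\varphi_n-\tilde\varphi_1^{\,n}|\le C|t|^3\sum_{i\le L}2^i\rho_{2^{L-i}}\le Cn|t|^3 .
\]
The $\kappa_n$ are bounded, and $\zeta=\varphi_1\cos(\sqrt{\kappa_1}\,t)=\tilde\varphi_1+O(t^4)$. Therefore
\begin{equation}\label{eq:small}
|\varphi_n-\zeta^n|\le C(t^2+n|t|^3).
\end{equation}

It remains to treat large values of $nt^2$. Fix $\Lambda\ge1$ with $e^{-\sigma^2\Lambda/12}\le1/8$. By \eqref{eq:small}, there is $C_1\ge2\E\Gamma$ such that $|\varphi_n-\zeta^n|\le C_1|t|$ whenever $nt^2\le\Lambda$. For $|t|\le t_1:=t_0\wedge(4C_1)^{-1}$, we extend this bound to all $n$ by induction.

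If $nt^2>\Lambda$, then $n\ge2$ and $m\ge n/3$, so $|\zeta^m|,|\zeta^{m'}|\le1/8$. By induction $|\varphi_{m'}|\le3/8$. Hence
\[
|\varphi_n-\zeta^n|\le|t|\,\E\Gamma+|\varphi_{m'}|\,|\varphi_m-\zeta^m|+|\zeta^m|\,|\varphi_{m'}-\zeta^{m'}|\le C_1|t| .
\]
For $|t|>t_1$ the proposition is trivial.
\end{proof}

\subsection{Comparison with a real random walk}

The bound in Proposition \ref{prop:char} is too weak to be inserted directly into \eqref{eq:smooth}. We therefore cut the walk into three pieces. One piece absorbs the factor $1/|t|$, and the other two are controlled by a concentration function.

Let $n\ge20$ and write $n=n_1+n_2+n_3$ with $n_i\in\{\lfloor n/3\rfloor,\lceil n/3\rceil\}$. Put $p_0=0$, $p_1=n_1$, $p_2=n_1+n_2$ and
\[
W=|g_{0,p_1}|+|g_{p_1,p_2}|+|g_{p_2,n}|,\qquad B=W-\tau(\w_n).
\]
Then $0\le W-Y_n\le B$ for both choices of $Y_n$. Let $Q_n^*(L)$ be the largest value of $Q(\cdot,L)$ for a sum of three independent variables distributed as $H_{0,m_1}$, $H_{0,m_2}$ and $H_{0,m_3}$, where $n/5\le m_i\le n/2$.

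\begin{lem}\label{lem:perturb}
For $L\ge1$ and $x\in\R$,
\[
\Prob(|W-x|\le L+B)\le CQ_n^*(L)+Ce^{-cn},
\]
with constants that do not depend on $n$, $L$ or $x$.
\end{lem}

\begin{proof}
We have $B=B_0+B_1+B_2$, where
\[
B_0=|\w_n|-\tau(\w_n),\quad B_1=\beta(g_{0,p_1},g_{p_1,n}),\quad B_2=\beta(g_{p_1,p_2},g_{p_2,n}).
\]
So it suffices to bound the probability of $\mathcal A=\{|W-x|\le L+3B_i\}$ for each $i$.

For $0\le r\le r_0:=\lfloor n/12\rfloor$, let $V_r=2U_{p_i,p_i+r}+K$. Let $W_r$ be defined like $W$, but with the steps in $(p_i,p_i+r]$ omitted. Then $|W-W_r|\le V_r$. Since $h-|\cdot|$ is bounded and $L\ge1$, we also have $Q(W_r,L)\le CQ_n^*(L)$. By Lemma \ref{lem:dev}, given the steps outside $(p_i,p_i+r]$, the event $B_i>V_r$ has probability at most $Ke^{-r/K}$.

Outside an event of probability $Ke^{-r_0/K}$, there is thus a least $r\le r_0$ with $B_i\le V_r$. The case $r=0$ contributes at most $CQ_n^*(L)$ to $\Prob(\mathcal A)$. Suppose that $r\ge1$ and $2^l\le V_r<2^{l+1}$, where $l\ge0$. On $\mathcal A$ we then have
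\[
|W_r-x|\le L+2^{l+3},\qquad B_i>V_{r-1},\qquad V_r\ge2^l .
\]
The first event depends only on the steps outside $(p_i,p_i+r]$, and its probability is at most $C2^lQ_n^*(L)$. Given those steps, Lemma \ref{lem:dev} and Chebyshev's inequality show that the other two events occur together with probability at most
\[
Ke^{-(r-1)/K}\wedge Cr^24^{-l}\le Ce^{-cr}2^{-3l/2}.
\]
Summing over $r$ and $l$ finishes the proof.
\end{proof}

The next lemma is proved by a recursion on the length of the walk. A recursion of this kind, in a different framework, is also used in \cite{CSXZ}.

\begin{lem}\label{lem:conc}
There is $L\ge1/t_0$ such that, for all $n\ge20$,
\[
Q_n^*(L)\le\frac C{\sqrt n}\qquad\text{and}\qquad\int_{-1/L}^{1/L}|\varphi_n|^2\,dt\le\frac C{\sqrt n}.
\]
\end{lem}

\begin{proof}
Let $L\ge1/t_0$ and $q_n=Q(H_{0,n},L)$. For the moment, our constants do not depend on $L$. By Proposition \ref{prop:char}, $|\varphi_{m}(t)|\le e^{-cnt^2}+C/L$ when $m\ge n/5$ and $|t|\le1/L$. Apply this to one of the three factors in the upper bound of \eqref{eq:Q}. For the other two, use Cauchy--Schwarz and the lower bound of \eqref{eq:Q}. This gives
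\begin{equation}\label{eq:rec}
Q_n^*(L)\le\frac{CL}{\sqrt n}+\frac CL\max_{n/5\le m\le n/2}q_m .
\end{equation}
Since $|H_{0,n}+n\lambda-W|\le C+B$, Lemma \ref{lem:perturb} gives $q_n\le CQ_n^*(L)+Ce^{-cn}$. Now fix $L$ so large that these two inequalities imply
\[
q_n\le\frac{C'}{\sqrt n}+\frac15\max_{n/5\le m\le n/2}q_m\qquad(n\ge20)
\]
for some $C'$. By induction, $\sqrt n\,q_n$ is bounded. Both claims now follow from \eqref{eq:rec} and \eqref{eq:Q}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:compare}]
We may assume $n\ge60$. Let $\tilde W=H_{0,p_1}+H_{p_1,p_2}+H_{p_2,n}+n\lambda$. Then $|\tilde W-W|\le C$ and $|\tilde W-Y_n|\le C+B$. By \eqref{eq:trivial} and Lemmas \ref{lem:perturb} and \ref{lem:conc}, we have $\dK(Y_n,\tilde W)\le C/\sqrt n$.

Replace the factors $\varphi_{n_i}$ by $\zeta^{n_i}$ one at a time. Proposition \ref{prop:char} gives
\[
\big|\varphi_{n_1}\varphi_{n_2}\varphi_{n_3}-\zeta^n\big|\le C|t|\sum_{i=1}^3\big(|\varphi_{n_i}|^2+|\zeta|^{2n_i}\big).
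\]
Take $L$ from Lemma \ref{lem:conc}. After division by $|t|$, the right-hand side has integral at most $C/\sqrt n$ over $[-1/L,1/L]$. Also $Q(S_n,L)\le C/\sqrt n$ by \eqref{eq:Esseen}. Hence \eqref{eq:smooth} gives $\dK(\tilde W,S_n)\le C/\sqrt n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:qm}]
Replace both $|\cdot|$ and $\tau$ by $f$. The defect $\beta$ is now bounded in absolute value, so Section \ref{sec:align} is not needed. The first paragraph of the proof of Lemma \ref{lem:h} becomes trivial, and we may take $\Gamma$ to be constant. The variable $|B|$ is bounded, so Lemma \ref{lem:perturb} is immediate with a constant in place of $B$. If $\sigma=0$, then the homogenization of $f$ equals $\lambda n$ on $\supp\mu^{*n}$ for all $n$, which we have excluded. The rest of the proof of Theorem \ref{thm:compare} is unchanged. The last assertion follows from \eqref{eq:Osipov}.
\end{proof}

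\subsection{Berry--Esseen theorem and its converse}

\begin{proof}[Proof of Theorem \ref{thm:BE}]
Note that $\varepsilon_n\to0$, and that $\sqrt n\,\varepsilon_n$ is positive and increases to $\E|g_1|^3\in(0,\infty]$. By Theorem \ref{thm:compare}, it suffices to prove the two bounds with $S_n$ in place of $Y_n$. The upper bound follows from \eqref{eq:Osipov}, because $\xi-|g_1|$ is bounded.

For the lower bound we give the short classical argument (cf.\ \cite{Hall}). Let $R(y)=e^{iy}-1-iy+y^2/2$. We have $|R(y)|\le y^2\wedge|y|^3$ and $|R'(y)|\le y^2/2$. For $y\ge0$ we also have
\[
\operatorname{Re}R(y)-\operatorname{Im}R(y)=\big(\cos y-1+\tfrac{y^2}2\big)+(y-\sin y)\ge c\,(y^2\wedge y^3).
\]
Since $\xi-|g_1|$ is bounded, the bound on $R'$ gives
\[
\zeta(t)=1-\sigma^2t^2/2+\E R(t|g_1|)+O(|t|^3).
\]
For $s\in[1/2,1]$, put $z_n(s)=n\,\E R(s|g_1|/\sqrt n)$. Then $|z_n|\le\varepsilon_n$ and $\operatorname{Re}z_n-\operatorname{Im}z_n\ge c\varepsilon_n$. Uniformly in $s$,
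\[
\zeta(s/\sqrt n)^n-e^{-\sigma^2s^2/2}=e^{-\sigma^2s^2/2}z_n(s)+O(\varepsilon_n^2+n^{-1/2}).
\]
Integrate this against a fixed non-zero smooth function $\chi\ge0$ supported in $[1/2,1]$. The result has modulus at least $c\varepsilon_n-C(\varepsilon_n^2+n^{-1/2})$.

On the other hand, let $\hat\chi(x)=\int\chi(s)e^{isx}\,ds$, and let $F_n$ and $F$ be the distribution functions of $(S_n-n\lambda)/\sqrt n$ and of the centered Gaussian law of variance $\sigma^2$. The same integral equals
\[
\int\hat\chi\,d(F_n-F)=-\int\hat\chi'\,(F_n-F)\,dx ,
\]
whose modulus is at most $C\sup|F_n-F|$. As $\varepsilon_n\to0$, the lower bound follows.

Items (1) and (2) follow from the behavior of $\sqrt n\,\varepsilon_n$. For (3), the tail bound implies $\varepsilon_n=O(n^{1-p/2})$ by integration, and conversely $n\,\Prob(|g_1|>\sqrt n)\le\varepsilon_n$.
\end{proof}

\section{Discussion and further questions}

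Theorem \ref{thm:compare} has an error term, while Theorem \ref{thm:heavy} does not. We do not know whether every non-arithmetic $\mu$, with no moment condition at all, admits a real random walk $S_n$ with $\dK(Y_n,S_n)=O(n^{-1/2})$. For heavy tails, the step law of $S_n$ would presumably have to record the cancellation between nearby large steps.

The geometry entered only through Lemmas \ref{lem:dev} and \ref{lem:Gamma}. The CLT also holds for word metrics on mapping class groups \cite{MS,ChoiI}, where it is proved using a weaker form of contraction. Proposition \ref{prop:Schottky} is not available there, and our results do not cover that case. It would be interesting to know whether Proposition \ref{prop:sum} remains true for these metrics.

\end{document}
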